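\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathbf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title[Smooth numbers are not a sumset]{Smooth numbers are not a sumset:\\ S\'ark\"ozy's conjecture for all exponents below $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\theta<1/2$, and let $y$ be any nondecreasing function with $2\le y(n)\le n^\theta$ for large $n$. We prove that the set of integers $n$ with no prime factor above $y(n)$ is not a nontrivial sumset, even after finitely many changes. We also prove that its translate by $1$ is not a nontrivial product set. Both statements were previously known for $y(n)<2^{-32}\log n$. In particular, S\'ark\"ozy's conjecture on the $n^\eps$-smooth numbers holds for every $0<\eps<1/2$.
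\end{abstract}

\maketitle

\section{Introduction}

Let $P(n)$ be the greatest prime factor of $n$, with $P(1)=1$. A \emph{$w$-smooth} number is a positive integer $n$ with $P(n)\le w$. For a nondecreasing function $y$ on $\N$ put
\[
F_y=\{n\in\N: P(n)\le y(n)\}.
\]
Write $S\sim T$ if the sets $S,T$ differ in finitely many elements. A set $S$ is \emph{totally a-primitive} if there are no $A,B\subset\N\cup\{0\}$ with $|A|,|B|\ge2$ and $A+B\sim S$. It is \emph{totally m-primitive} if there are no $A,B\subset\N$ with $|A|,|B|\ge2$ and $A\cdot B\sim S$.

S\'ark\"ozy \cite{Sa} conjectured that $F_y$ is totally a-primitive when $y(n)=n^\eps$ and $0<\eps<1$. He also made the weaker conjecture that it has no decomposition into three summands. These are Conjectures A and B in \cite{GHS1}.

\subsection*{Previous results}
Gy\H{o}ry, Hajdu and S\'ark\"ozy \cite{GHS1} proved that $F_y$ is totally a-primitive and $F_y+1$ is totally m-primitive if $y(n)\to\infty$ and
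\[
y(n)<2^{-32}\log n\quad\text{for large }n.
\]
To my knowledge this is the largest range in which either statement was known. In \cite{GHS2} they showed that some upper bound on $y$ is needed: $F_y$ is not totally a-primitive if $n/2<y(n)<n$.

Elsholtz and Harper \cite{EH} treated the range $(\log n)^D\le y(n)\le n^{c}$, for a large absolute constant $D$ and a small absolute constant $c$, under a regularity condition on $y$. They showed that each summand of a binary decomposition would have $O(\sqrt x\log^4x)$ elements up to $x$, and deduced that there is no ternary decomposition. The binary conjecture appears to have remained open for every $\eps$. A proof of Ostmann's analogous conjecture for the primes was recently announced in \cite{OA}; it is not used here.

\subsection*{New results}

\begin{theorem}\label{main}
Let $0<\theta<1/2$, and let $y$ be a nondecreasing function with $2\le y(n)\le n^\theta$ for all large $n$. Then
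\begin{enumerate}
\item[(a)] $F_y$ is totally a-primitive;
\item[(b)] $F_y+1$ is totally m-primitive.
\end{enumerate}
\end{theorem}

No regularity is assumed beyond monotonicity. The theorem contains both theorems of \cite{GHS1}. Since a ternary decomposition gives a binary one, it also has the following consequence.

\begin{corollary}
S\'ark\"ozy's binary and ternary conjectures hold for every $0<\eps<1/2$.
\end{corollary}

The range $1/2\le\eps<1$ is not settled in this paper.

\subsection*{Method and credits}
The proof of (a) has four main steps.
\begin{enumerate}
\item Cauchy's determinant shows that if $A+B$ consists of $Y$-smooth numbers, then one summand has not many more than $Y$ elements.
\item If $y$ grows like a power, the large sieve applied at two different scales reduces this bound to a power of a logarithm.
\item On a short progression $q,2q,\dots,Mq$ with $q$ smooth, smooth numbers are unusually dense. We show that $A+B$ cannot cover them. This suffices up to the exponent $1/3$.
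\item For exponents between $1/3$ and $1/2$ we replace the progression by a weight that counts prime factors near $x^{1/4}$. We use a fourth moment if both summands are infinite, and an entropy argument if one is finite.
\end{enumerate}

Nair \cite{Na} used determinants of Cauchy type to bound least common multiples. Comparing sums with differences prime by prime is also in the spirit of Gallagher's larger sieve and, if I recall correctly, of a recently announced solution of Erd\H{o}s Problem 126. Lemma \ref{sieve} is a form of the sieve argument in \cite{EH}. For very small $y$ we use $S$-unit equations as in \cite{GHS1}. Lemma \ref{entropy} is a version of Tao's entropy decrement argument \cite{Ta}, in the conditional form of Tao and Ter\"av\"ainen \cite{TT}; Ter\"av\"ainen \cite{Te} applied that method to smooth numbers. All these lemmas are proved below.

\section{Preliminaries}

The letter $p$ denotes a prime. For a set $S$ we write $S(x)=|S\cap[0,x]|$. The number of $w$-smooth numbers up to $T$ is $\Psi(T,w)$. Besides the estimates of Chebyshev and Mertens and basic facts on Shannon entropy, we use three known results.

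\smallskip\noindent\emph{Dickman's theorem.} For fixed $v\ge1$ we have $\Psi(w^v,w)\gg_v w^v$ as $w\to\infty$.

\smallskip\noindent\emph{The large sieve} \cite{Mo}. If a subset of $N$ consecutive integers misses $\omega(p)$ classes modulo each prime $p\le Q$, then it has at most $(N+Q^2)/\sum_{p\le Q}\omega(p)/p$ elements.

\smallskip\noindent\emph{The Beukers--Schlickewei bound} (\cite{BS}; see \cite[Lemma 2.1]{GHS1}). For nonzero rationals $\alpha,\beta$, the equation $\alpha u+\beta v=1$ has at most $2^{16(\pi(Y)+1)}$ solutions in $Y$-smooth numbers $u,v$.

\smallskip
We also note that if $w,T\to\infty$ and $T\le w^{v+o(1)}$ with $v\ge1$ fixed, then
\begin{equation}\label{mertens}
\Psi(T,w)\ge \lfloor T\rfloor-\sum_{w<p\le T}\frac Tp\ge(1-\log v-o(1))T.
\end{equation}

\subsection*{Standing assumptions}
Put $a*b=a+b$ in the \emph{additive case} and $a*b=ab-1$ in the \emph{multiplicative case}. We may assume that $y\ge2$ everywhere, and we set $y(t)=y(\lfloor t\rfloor)$ for real $t\ge1$. Write $F=F_y$. Suppose for a contradiction that
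\[
A*B\sim F,\qquad |A|,|B|\ge2 .
\]
Implied constants may depend on $A,B,y$ and on fixed parameters.

Fix an integer $n_0\ge4$ such that $A*B$ and $F$ agree on $[n_0,\infty)$. Since $a*b\ge\max(a,b)-1$, we have the following fact, used throughout:
\begin{equation}\label{basic}
a\in A,\ b\in B,\ \max(a,b)>n_0,\ a*b\le T\quad\Longrightarrow\quad a*b\text{ is $y(T)$-smooth}.
\end{equation}
For the same reason,
\begin{equation}\label{count}
A(x)B(x)\ge F(x)-O(1).
\end{equation}
Put $k(x)=\min(A(x),B(x))$.

\begin{lemma}\label{cauchy}
Let $x\ge4$, and let $U,V\subset[4,x]$ be sets of integers such that $u*v$ is $Y$-smooth for all $u\in U$, $v\in V$. Then
\[
\min(|U|,|V|)\le 2\pi(Y)\Big(\frac{\log x}{\log 2}\Big)^2 .
\]
\end{lemma}

\begin{proof}
We may assume both sets are nonempty. Put $n=\lceil\min(|U|,|V|)\log2/\log x\rceil$. By the pigeonhole principle there are $R,S\ge4$, distinct $u_1,\dots,u_n\in U\cap[R,2R)$, and distinct $v_1,\dots,v_n\in V\cap[S,2S)$. For either operation we have $u_i*v_j\ge2\sqrt{RS}$, and Cauchy's determinant formula gives
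\[
0<\Big|\det\Big(\frac1{u_i*v_j}\Big)\Big|
=\frac{\prod_{i<j}|u_i-u_j|\,|v_i-v_j|}{\prod_{i,j}(u_i*v_j)}
\le\frac{(RS)^{n(n-1)/2}}{(2\sqrt{RS})^{n^2}}\le2^{-n^2}.
\]
Let $L$ be the least common multiple of the numbers $u_i*v_j$. Then $L^n$ times the determinant is a nonzero integer, so $L\ge2^n$. Each prime power dividing $L$ is at most $x^2$, so $L\le x^{2\pi(Y)}$. Hence $n\le2\pi(Y)\log x/\log2$.
\end{proof}

\begin{lemma}\label{sieve}
Let $x\ge3$, and let $H\subset[0,x]$ be a set of $k\ge1$ integers, positive in the multiplicative case. Let $3\le Z<Q$, and suppose that
\[
\sigma:=\sum_{Z<p\le Q}\frac1p\ge\frac{2k\log x}{Z}.
\]
Let $N\ge Q^2$, and let $E$ lie in an arithmetic progression of at most $N$ integers with $Z$-smooth common difference. If $h*b$ is $Z$-smooth for all $h\in H$, $b\in E$, then $|E|\le4N/(\sigma k)$.
\end{lemma}

\begin{proof}
For $Z<p\le Q$ let $\omega(p)$ be the number of classes $t$ modulo $p$ such that $p\mid h*t$ for some $h\in H$. The set $E$ misses these classes. List the nonzero elements of $H$ and, with multiplicity, the positive differences of elements of $H$. The list has at most $k^2$ entries, each with at most $\log x$ prime factors above $Z$. Also $k-\omega(p)$ is at most the number of entries divisible by $p$. Therefore
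\[
\sum_{Z<p\le Q}\frac{\omega(p)}p\ge k\sigma-\frac{k^2\log x}Z\ge\frac{k\sigma}2 .
\]
None of these primes divides the common difference, so we may apply the large sieve to the indices of the progression.
\end{proof}

The proof of Theorem \ref{main} splits into three cases, according to the growth of $y$:
\begin{enumerate}
\item[I.] $\liminf y(n)/\sqrt{\log n}=0$;
\item[II.] $y(n)\gg\sqrt{\log n}$ and $\liminf \log y(n)/\log n=0$;
\item[III.] $\liminf\log y(n)/\log n>0$.
\end{enumerate}

\section{Case I}

There are arbitrarily large integers $X$ such that $Y:=y(X)\le\sqrt{\log X}$ and the minimum of $y(n)/\sqrt{\log n}$ over $2\le n\le X$ is attained at $X$. Put $w=\max(2,Y/3)$, $s=\pi(w)$ and $x=\sqrt X$. Then $y(n)\ge w$ for $n\ge X^{1/9}$. Chebyshev's estimates give $\pi(Y)\ll s$ and $s\log w\ll\sqrt{\log X}$.

Let $q$ be a power of $2$ in $[X^{1/9},2X^{1/9})$. The numbers
\[
q\prod_{p\le w}p^{e_p},\qquad 0\le e_p\le\frac{\log X}{4s\log w},
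\]
are distinct elements of $F\cap[1,x]$. Hence $F(x)\ge(\log X)^{s/3}$ for large $X$.

Fix $a_1<a_2$ in $A$. For $b\in B\cap(n_0,x]$ the numbers $u=a_2*b$ and $v=a_1*b$ are $Y$-smooth, and they determine $b$. They satisfy $u-v=a_2-a_1$ in the additive case and $a_1u-a_2v=a_2-a_1$ in the multiplicative case. The Beukers--Schlickewei bound gives $B(x)\le e^{O(s)}$. Likewise $A(x)\le e^{O(s)}$. This contradicts \eqref{count} for large $X$.

\section{Case II}

Let $X\to\infty$ through integers such that the minimum of $\log y(n)/\log n$ over $2\le n\le X$ is attained at $X$. Put $Y=y(X)$ and $x=\sqrt X$. Then
\[
Y=x^{o(1)},\qquad \log x\ll Y^2,\qquad y(n)\ge Y^{1/3}\quad\text{for }n\ge X^{1/3}.
\]
After passing to a subsequence and possibly exchanging $A$ and $B$, we may assume that $H=A\cap[0,x]$ has $k=k(x)$ elements. Lemma \ref{cauchy}, applied to the elements of $A$ and $B$ in $(n_0,x]$, gives $k\ll Y^5$. Put
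\[
Z=Y^8,\qquad M=Z^6,
\]
so that $k\log x=o(Z)$. Let $q$ be a power of $2$ with $x/4<qM\le x/2$. Thus $q=x^{1-o(1)}$.

If $m\le M$ is $Y^{1/3}$-smooth, then $qm\in F$. By Dickman's theorem there are $\gg M$ such $m$. For $a\in H$ define
\[
E_a=\{1\le m\le M:\ qm=a*b\text{ for some }b\in B\cap(n_0,x]\}.
\]
Only $O(k)$ numbers have the form $a*b$ with $a\in H$ and $b\le n_0$. Hence $\sum_{a\in H}|E_a|\gg M$. We shall prove that, uniformly in $a\in H$,
\begin{equation}\label{Ea}
|E_a|\ll\frac MZ+\frac Mk\cdot\frac{\log Z}{\log x}.
\end{equation}
Summing over $a$ then gives $\sum_a|E_a|=o(M)$, a contradiction.

In the multiplicative case, $a\mid qm+1$ confines $E_a$ to one class modulo $a$. So \eqref{Ea} holds if $a>Z$, and in this case we may assume $a\le Z$.

Fix $a_1<a_2$ in $A$. We choose $a'\in\{a_1,a_2\}$ and a linear polynomial $L$ as follows.
\begin{itemize}
\item In the additive case, choose $a'$ so that the $2$-adic valuation of $a'-a$ is at most that of $a_2-a_1$. Put $L(m)=qm+a'-a$. If $qm=a+b$, then $L(m)=a'+b$.
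\item In the multiplicative case, choose $a'\ne a$. Put $L(m)=a'qm+a'-a$. If $qm=ab-1$, then $L(m)=a(a'b-1)$.
\end{itemize}
In both cases $L(m)$ is $Z$-smooth for $m\in E_a$, and the greatest common divisor of the coefficients of $L$ is at most $Z$. Divide $L$ by this divisor to get a primitive polynomial $L^*$. For each $d$, the condition $d\mid L^*(m)$ defines at most one class modulo $d$.

The leading coefficient of $L^*$ is at least $q/Z\ge\sqrt x$. So at most one $m\in E_a$ has $L^*(m)<\sqrt x$. At most $Z(M/Z^2+1)$ values $m\in E_a$ have $L^*(m)$ divisible by a prime power exceeding $Z^2$. Let $\mathcal D$ be the set of $Z$-smooth prime powers up to $Z^2$. Summing $\log L^*(m)$ over the remaining $m$ gives
\begin{equation}\label{logsum}
\big(|E_a|-O(M/Z)\big)\frac{\log x}2\le\sum_{d\in\mathcal D}\Lambda(d)\,|\{m\in E_a: d\mid L^*(m)\}|.
\end{equation}

Fix $d\in\mathcal D$. The elements $b$ that correspond to the $m$ counted on the right lie in a progression of at most $2M/d$ terms. Its difference is $qd$ in the additive case and $q\operatorname{lcm}(a,d)/a$ in the multiplicative case, and so it is $Z$-smooth. Lemma \ref{sieve} applies with $Q=Z^2$ and $N=2M/d\ge Q^2$, since $\sigma\to\log2$. It bounds the number of these $b$ by $O(M/(dk))$. As $\sum_{d\le Z^2}\Lambda(d)/d\ll\log Z$, inequality \eqref{logsum} yields \eqref{Ea}. This completes Case II.

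\section{Case III: scales, and the multiplicative problem}

From now on
\[
\eps:=\liminf_{n\to\infty}\frac{\log y(n)}{\log n}\in(0,\theta].
\]
Fix $\theta<\theta_1<\theta_2<1/2$. By Dickman's theorem and \eqref{count},
\begin{equation}\label{dense}
F(x)\gg x\quad\text{and}\quad A(x)B(x)\gg x\qquad\text{for all large }x.
\end{equation}
For any fixed $C\ge1$ there is a sequence of $x\to\infty$ along which
\begin{equation}\label{scales}
Y:=y(Cx)=x^{\eps+o(1)},\qquad Y_0:=y(x/\log x)=x^{\eps+o(1)}.
\end{equation}
Indeed, choose the sequence so that the first relation holds. The second then follows from $Y_0\le Y$ and the definition of $\eps$. Every $Y_0$-smooth number greater than $x/\log x$ belongs to $F$.

In the rest of this section we treat the multiplicative case.

\subsection{One factor is finite}
Fix $0<\delta<\theta_1$ with $(1+\delta)\theta<\theta_1$. For large $N$, apply Lemma \ref{sieve} with $x=N$, $H=A\cap[1,N^\delta]$, $E=B\cap(n_0,N]$, $Z=N^{\theta_1}$ and $Q=N^{\theta_2}$. Together with the symmetric statement, this gives
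\[
B(N)\ll N/A(N^\delta),\qquad A(N)\ll N/B(N^\delta).
\]
For any large $x$, counting products $ab\le x$ and using \eqref{dense} gives
\[
x\ll\sum_{a\in A,\ a\le\sqrt x}B(x/a)+\sum_{b\in B,\ b\le\sqrt x}A(x/b).
\]
With $t=x^{\delta/2}$ it follows that
\begin{equation}\label{harm}
1\ll\frac1{A(t)}\sum_{a\in A,\ a\le\sqrt x}\frac1a+\frac1{B(t)}\sum_{b\in B,\ b\le\sqrt x}\frac1b .
\end{equation}
In particular $k(t)\ll\log t$ for all large $t$.

By symmetry we may now assume that $A(x)\ll\log x$ for arbitrarily large $x$. For these $x$ we have $B(t)\gg t/\log x$ by \eqref{dense}. So \eqref{harm} gives
\[
1\ll\frac{1+\log A(t)+A(x)/t}{A(t)}+\frac{\log^2x}{t}.
\]
Hence $A(t)$ stays bounded, and $A$ is finite.

\subsection{A finite factor is impossible}
Let $a'\ge2$ be the largest element of $A$, and take $x$ as in \eqref{scales} with $C=2a'$. Put $M=x^{1.1\eps}$, and choose $q=2^j\prod_{a\in A}a$ with $x/2<qM\le x$. Let $\mathcal M$ be the set of $Y_0$-smooth $m\in(2M/\log x,M]$. By \eqref{mertens}, $|\mathcal M|\ge0.9M$ for large $x$.

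For $m\in\mathcal M$ we have $qm\in F$, so $qm+1=ab$ with $a\in A$ and $b\in B$. Since $a\mid q$, this forces $a=1$ and $b=qm+1$. Therefore
\[
L(m)=a'qm+a'-1=a'b-1
\]
is $Y$-smooth. Let $L^*$ be $L$ divided by the greatest common divisor of its coefficients, which is less than $a'$. Then $L^*(m)\ge x^{1-o(1)}$ on $\mathcal M$.

We use a classical deletion argument of Erd\H{o}s. For each $p\le Y$ choose $m_p\in[1,M]$ maximizing the power of $p$ in $L^*(m_p)$. For each $i\ge1$, at most $M/p^i$ integers $m\in[1,M]$ other than $m_p$ satisfy $p^i\mid L^*(m)$. Delete all the $m_p$ from $\mathcal M$; there are at most $Y=o(M)$ of them. Summing $\log L^*(m)$ over the rest gives
\[
(0.9-o(1))M\log x\le M\sum_{p\le Y}\frac{\log p}{p-1}=(\eps+o(1))M\log x .
\]
This is false, and Theorem \ref{main}(b) is proved.

\section{Case III: the additive problem}

From now on $a*b=a+b$.

\subsection{One summand is very thin}

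\begin{lemma}\label{thin}
We have $k(x)\le(\log x)^{O(1)}$ for all large $x$.
\end{lemma}

\begin{proof}
Lemma \ref{cauchy} gives $k(x)\ll x^\theta\log^2x$. Put $N=x^{2\theta_2}<x$. Apply Lemma \ref{sieve} with $Z=x^{\theta_1}$, $Q=x^{\theta_2}$, $E=B\cap(n_0,N]$, and any $H\subset A\cap[0,x]$ of size $k(x)$. This gives $B(N)\ll N/k(x)$. By symmetry $A(N)\ll N/k(x)$ as well. Hence, by \eqref{dense},
\[
N\ll k(N)\max(A(N),B(N))\ll \frac{N\,k(N)}{k(x)}.
\]
So $k(x)\le C_1k(x^{2\theta_2})$ for a constant $C_1$ and all large $x$. Since $2\theta_2<1$, iterating this $O(\log\log x)$ times proves the lemma.
\end{proof}

Now let $x\to\infty$ along a sequence satisfying \eqref{scales} with $C=2$. After passing to a subsequence and possibly exchanging $A$ and $B$, we have
\[
H:=A\cap[0,x],\qquad 2\le k:=|H|\le(\log x)^{O(1)}.
\]
Put $B_0=B\cap(n_0,x]$. We record two facts.
\begin{enumerate}
\item[(S1)] Every element of $H+B_0$ is $Y$-smooth.
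\item[(S2)] All but $O(k)$ of the $Y_0$-smooth numbers in $(x/\log x,x]$ lie in $H+B_0$.
\end{enumerate}

\subsection{A second moment estimate}
Let $\Delta$ be the product of the positive differences of elements of $H$. It has at most $k^2\log x$ distinct prime factors. So the least prime $\ell\nmid\Delta$ satisfies $\ell\le(\log x)^{O(1)}$. Define
\[
z=\exp\big(\sqrt{\log x}\big),\qquad \mathcal P=\{p: z<p\le Y,\ p\nmid\Delta\},\qquad w_p=\frac{\log p}{\log x},
\]
\[
g(n)=\sum_{p\in\mathcal P}w_p\Big(\one_{p\mid n}-\frac1p\Big),\qquad
\kappa=\frac{\eps^2}{2(1-\eps)^2}.
\]
By Mertens' estimates,
\begin{equation}\label{wp}
\sum_{p\in\mathcal P}\frac{w_p}p=\eps+o(1),\qquad\sum_{p\in\mathcal P}\frac{w_p^2}p=\frac{\eps^2}2+o(1).
\end{equation}

We compute moments as follows. Let $r\le4$, let $p_1,\dots,p_r$ be primes, not necessarily distinct, and let $\Omega_i$ be a set of at most $k$ classes modulo $p_i$. Expanding into indicators of residue classes gives
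\begin{equation}\label{crt}
\sum_{1\le m\le N}\ \prod_{i=1}^r\Big(\one_{m\bmod p_i\in\Omega_i}-\frac{|\Omega_i|}{p_i}\Big)=N\mu+O(k^r),
\end{equation}
where $\mu$ is the mean of the product over a period. By the Chinese remainder theorem, $\mu$ factors over the distinct primes.

\begin{lemma}\label{second}
Fix $\eta>0$. Let $q\ge1$ be a power of $\ell$ such that $M:=x/q\ge x^{2\eps+\eta}$.
\begin{enumerate}
\item[(i)] Let $h$ be an integer coprime to $q$, and fix $K>0$. Among the $m\in[1,M]$ for which $qm+h$ is $Y$-smooth, all but $O(M/(\log x)^K)$ satisfy $g(qm+h)\ge1-\eps-o(1)$.
\item[(ii)] Let $J$ be a translate of a nonempty subset of $H$, with all elements coprime to $q$. Then
\[
|\{1\le m\le M:\ qm+h\text{ is $Y$-smooth for all }h\in J\}|\le(\kappa+o(1))\frac M{|J|}.
\]
\end{enumerate}
The estimates are uniform in $q$, $h$ and $J$.
\end{lemma}

\begin{proof}
(i) Write $n=qm+h>0$ and $D=\exp((\log x)^{3/4})$. For each $d$, at most $M/d+1$ values of $m$ have $d\mid n$. Discard those $m$ for which $n\le x/z$, or $p\mid n$ for a prime $p>z$ dividing $\Delta$, or $p^2\mid n$ for a prime $p\in(z,Y]$. Their number is $O(k^2M(\log x)/z+Y)$.

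Also discard those $m$ for which the largest $z$-smooth divisor of $n$ exceeds $D$. Such an $n$ has a $z$-smooth divisor in $(D,Dz]$, and $Dz\le M$. By Rankin's trick the number of these $m$ is at most
\[
2M\sum_{\substack{d>D\\ P(d)\le z}}\frac1d\le2MD^{-1/\log z}\prod_{p\le z}\big(1-p^{-1+1/\log z}\big)^{-1}\le Me^{-(\log x)^{1/4}}(\log x)^{O(1)}.
\]
In all we have discarded $O(M/(\log x)^K)$ values. For each remaining $Y$-smooth $n$, the product of the primes in $\mathcal P$ that divide $n$ is at least $x/(zD)=x^{1-o(1)}$. Now use \eqref{wp}.

(ii) Put $G(m)=\sum_{h\in J}g(qm+h)$. No prime in $\mathcal P$ divides $q\Delta$. Hence
\[
G(m)=\sum_{p\in\mathcal P}w_p\Big(\one_{m\bmod p\in\Omega_p}-\frac{|J|}p\Big)
\]
with sets $\Omega_p$ of exactly $|J|$ classes. By \eqref{crt} and \eqref{wp},
\[
\sum_{1\le m\le M}G(m)^2\le M|J|\sum_{p\in\mathcal P}\frac{w_p^2}p+O(k^2Y^2)=\Big(\frac{\eps^2}2+o(1)\Big)M|J|.
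\]
By (i) with $K$ large, all but $o(M/k)$ of the $m$ to be counted satisfy $G(m)\ge(1-\eps-o(1))|J|$. The bound follows.
\end{proof}

\subsection{The range $\eps\le1/3$}
Here $\kappa\le1/8$. Choose a power $q$ of $\ell$ with $M=x/q=x^{2.1\eps+o(1)}$. By \eqref{mertens} and (S2), at least $(1-\log2.1-o(1))M$ integers $m\in[1,M]$ have $qm\in H+B_0$.

If $qm\in a+B_0$ with $a\in H$, then by (S1) the number $qm+h$ is $Y$-smooth for every $h$ in
\[
J_a=\{a'-a:\ a'\in H,\ a'\ne a\}.
\]
The elements of $J_a$ are coprime to $\ell$. By Lemma \ref{second}(ii), the number of $m\in[1,M]$ with $qm\in H+B_0$ is therefore at most
\[
\frac k{k-1}(\kappa+o(1))M\le\Big(\frac14+o(1)\Big)M .
\]
Since $1-\log2.1>0.258$, this is a contradiction.

\subsection{The range $1/3<\eps<1/2$: a weight}
The function
\[
\phi(u)=1-\log\frac{3u}4-\frac1{2(u-1)^2}
\]
is positive on $[2,3]$. Indeed, $\phi'(u)$ has the sign of $u-(u-1)^3$, which is decreasing there, so the minimum of $\phi$ is at an endpoint. We have $\phi(2)=\frac12-\log\frac32>0$ and $\phi(3)=\frac78-\log\frac94>0$.

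Taking $u=1/\eps$, we can therefore fix $0<s<t<1/4$ such that
\begin{equation}\label{gap}
\rho_0:=1-\log\frac{1-s}\eps>\kappa .
\end{equation}
Let $\mathcal Q$ be the set of primes in $(x^s,x^t]$ that do not divide $\Delta$. Put
\[
\nu(n)=\sum_{p\in\mathcal Q}\one_{p\mid n},\qquad\lambda_x=\sum_{p\in\mathcal Q}\frac1p,\qquad f(n)=\nu(n)-\lambda_x .
\]
Then $\lambda_x\to\lambda:=\log(t/s)>0$. Let $\psi$ be the indicator function of the $Y_0$-smooth numbers. The functions $\psi,\nu,f,g$ are bounded on $[1,x^2]$, uniformly in $x$. Since $x^t<Y_0$, estimate \eqref{mertens} gives
\begin{equation}\label{bias}
\sum_{1\le n\le N}\nu(n)\psi(n)=\sum_{p\in\mathcal Q}\Psi(N/p,Y_0)\ge(\lambda\rho_0-o(1))N
\end{equation}
uniformly for $x/\log x\le N\le x$.

\subsection{The range $1/3<\eps<1/2$ with $A$ infinite}
Here $k\to\infty$. By (S1) and Lemma \ref{second}(ii) with $q=1$ and $J=H$,
\[
|B_0|\le(\kappa+o(1))x/k .
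\]
Put $T(b)=\sum_{a\in H}f(a+b)$. Then $T(b)=\sum_{p\in\mathcal Q}(\one_{b\bmod p\in\Omega_p}-k/p)$ with $|\Omega_p|=k$. Over a full period the summands are independent, have mean zero, and are bounded by $1$. Their variances sum to at most $k\lambda_x$. So \eqref{crt} gives
\[
\sum_{1\le b\le x}T(b)^4\ll k^2x+k^4x^{4t}\ll k^2x .
\]
By H\"older's inequality,
\[
\sum_{b\in B_0}|T(b)|\ll(x/k)^{3/4}(k^2x)^{1/4}=xk^{-1/4}=o(x).
\]
Now \eqref{bias} and (S2) give
\[
(\lambda\rho_0-o(1))x\le\sum_{b\in B_0}\sum_{a\in H}\nu(a+b)=k\lambda_x|B_0|+\sum_{b\in B_0}T(b)\le(\lambda\kappa+o(1))x .
\]
This contradicts \eqref{gap}.

\section{The last case: $1/3<\eps<1/2$ and $A$ finite}

We keep the notation of the previous section. Now $H=A$, and $k\ge2$ is fixed. The plan is to show that weighting $n$ by $\nu(n)$ does not change the second moments of the $g(n+h)$ with $h\ne0$.

\subsection{A limiting process}
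Let $\mathbf n$ be a random integer in $(x/\log x,x]$, equal to $n$ with probability proportional to $1/n$. The vector $\xi(n)=(\psi(n),f(n),g(n))$ lies in a fixed compact cube $\mathcal K\subset\mathbb R^3$ for $1\le n\le x^2$. By compactness and a diagonal argument, along a subsequence of our $x$ all finite-dimensional distributions of
\[
\big((\xi(\mathbf n+j))_{j\in\Z},\ (\mathbf n\bmod p)_p\big)
\]
converge weakly. Let $((\xi_j)_{j\in\Z},(r_p)_p)$ be a process with the limiting distributions, and write $\xi_j=(\psi_j,f_j,g_j)$. Almost surely $\psi_0\in\{0,1\}$ and $\lambda+f_0\ge0$.

\begin{lemma}\label{process}
The process has the following properties.
\begin{enumerate}
\item[(i)] It is stationary: $((\xi_{j+1})_j,(r_p+1)_p)$ has the same law as $((\xi_j)_j,(r_p)_p)$. The $r_p$ are independent and uniformly distributed.
\item[(ii)] For every continuous $\Phi:\mathcal K^3\to\mathbb R$, all integers $h,h'$ and every prime $p$,
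\[
\E\,p\one_{r_p=0}\,\Phi(\xi_0,\xi_{ph},\xi_{ph'})=\E\,\Phi(\xi_0,\xi_h,\xi_{h'}).
\]
\item[(iii)] $\E\,g_ig_j=\frac{\eps^2}2\one_{i=j}$.
\item[(iv)] $\E\,f_{i_1}f_{i_2}f_{i_3}f_{i_4}=0$ if $i_1\notin\{i_2,i_3,i_4\}$.
\item[(v)] $\E\,(\lambda+f_0)\psi_0\ge\lambda\rho_0$.
\item[(vi)] Almost surely, if $\psi_0=1$ then there is $a\in A$ with $g_h\ge1-\eps$ for all $h\in J_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate from the choice of $\mathbf n$.

For (ii), note that the total weight $\sum1/n$ is asymptotic to $\log\log x$. So for fixed $p$ and uniformly bounded $G$ we have $\E\,p\one_{p\mid\mathbf n}G(\mathbf n)=\E\,G(p\mathbf n)+o(1)$. Take $G(n)=\Phi(\xi(n),\xi(n+ph),\xi(n+ph'))$. For large $x$ we have $p\le z$, and then $\xi(pn)=\xi(n)$ for all $n$. This gives (ii).

By partial summation, an asymptotic value or lower bound for the means of a bounded sequence over $[1,N]$, uniform for $x/\log x\le N\le x$, also holds for its expectation at $\mathbf n$. Thus (v) follows from \eqref{bias}. In the same range of $N$, \eqref{crt} gives
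\[
\frac1N\sum_{1\le n\le N}g(n+i)g(n+j)=\sum_{p\in\mathcal P}w_p^2\Big(\frac{\one_{i=j}}p-\frac1{p^2}\Big)+O(Y^2/N),
\]
and (iii) follows from \eqref{wp}.

For (iv), expand $\prod_lf(n+i_l)$ as a sum over $p_1,\dots,p_4\in\mathcal Q$ and apply \eqref{crt}. The total error is $O(x^{4t})=o(N)$. The mean $\mu$ vanishes unless $p_1\in\{p_2,p_3,p_4\}$. In that case the factor of $\mu$ at $p_1$ is $O(p_1^{-2})$, because for large $x$ the number $i_1$ is not congruent to any of $i_2,i_3,i_4$ modulo $p_1$. The factor at any other prime $p$ that occurs is $O(1/p)$. So the sum of the means is $O(\sum_{p\in\mathcal Q}p^{-2})=o(1)$.

Finally, (S1), (S2) and Lemma \ref{second}(i) with $q=1$ show that
\[
\psi(n)\min_{a\in A}\max_{h\in J_a}\max\big(0,\,1-\eps-g(n+h)\big)=o(1)
\]
for all but $O(x/\log^2x)$ integers $n\in(x/\log x,x]$. The exceptions have probability $o(1)$. Taking expectations and passing to the limit gives (vi).
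\end{proof}

\subsection{Entropy decrement}

\begin{lemma}\label{entropy}
Fix integers $h,h'$ and a continuous $\Phi:\mathcal K^3\to\mathbb R$. Put $c(j)=\E\,\Phi(\xi_0,\xi_{jh},\xi_{jh'})$. For every $\delta>0$, the primes $p$ with $|c(p)-c(1)|>\delta$ have a convergent sum of reciprocals.
\end{lemma}

\begin{proof}
We may assume $|\Phi|\le1$. Round each $\xi_j$ to a point $\tilde\xi_j$ of a finite subset of $\mathcal K$, by a fixed Borel rule so fine that rounding the arguments changes $\Phi$ by at most $\delta/4$. Put $R=1+\max(|h|,|h'|)$ and
\[
W_m=(\tilde\xi_j)_{-R2^m<j\le R2^m},\qquad S_m=(r_p)_{p\le2^m},\qquad e_m=2^{-m}\Ent(W_m\mid S_{m-1}),
\]
where $\Ent$ is Shannon entropy. For $2^{m-1}<p\le2^m$ let $I_p=\Ent(r_p)-\Ent(r_p\mid W_m)$ be the mutual information of $r_p$ and $W_m$.

The vector $W_{m+1}$ consists of two translates of $W_m$, and translation permutes the values of $S_m$. So stationarity gives $\Ent(W_{m+1}\mid S_m)\le2\Ent(W_m\mid S_m)$. Since the $r_p$ are independent,
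\begin{align*}
\Ent(W_m\mid S_{m-1})-\Ent(W_m\mid S_m)&=\Ent(S_m\mid S_{m-1})-\Ent(S_m\mid S_{m-1},W_m)\\
&\ge\sum_{2^{m-1}<p\le2^m}I_p .
\end{align*}
Hence $e_m-e_{m+1}\ge2^{-m}\sum_{2^{m-1}<p\le2^m}I_p$. Summing over $m\ge1$ gives
\begin{equation}\label{info}
\sum_p\frac{I_p}p\le2e_1<\infty .
\end{equation}

Let $2^{m-1}<p\le2^m$. By Lemma \ref{process}(i) and (ii),
\[
c(1)-c(p)=\sum_{j=1}^p\E\Big(\one_{r_p=-j}-\frac1p\Big)\Phi(\xi_j,\xi_{j+ph},\xi_{j+ph'}).
\]
Rounding changes the right side by at most $\delta/2$. After rounding, each value of $\Phi$ in the sum is a function of $W_m$. So the rounded sum is bounded in absolute value by the $\ell^1$ distance between the joint law of $(W_m,r_p)$ and the product of its marginals. By Pinsker's inequality this distance is at most $\sqrt{2I_p}$. Thus $|c(1)-c(p)|\le\delta/2+\sqrt{2I_p}$, and the lemma follows from \eqref{info}.
\end{proof}

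\begin{lemma}\label{triple}
For all nonzero integers $h,h'$, not necessarily distinct,
\[
\E\,(\lambda+f_0)\psi_0\,g_h=0\qquad\text{and}\qquad\E\,f_0\,g_h\,g_{h'}=0 .
\]
\end{lemma}

\begin{proof}
First let $c(j)=\E\,(\lambda+f_0)\psi_0g_{jh}$. The $g_{jh}$ are orthogonal by Lemma \ref{process}(iii), so $c(j)\to0$ by Bessel's inequality. Since $\sum_p1/p$ diverges, Lemma \ref{entropy} forces $c(1)=0$.

Next let $c(j)=\E\,f_0g_{jh}g_{jh'}$. By stationarity $c(j)=\E\,g_0v_j$, where $v_j=f_{-jh'}\,g_{j(h-h')}$. For $d\ge1$, stationarity also gives
\[
\E\,v_jv_{j+d}=\E\,\big(f_{-jh}f_{-jh-dh'}\big)\big(g_0g_{d(h-h')}\big).
\]
For fixed $d$ the bounded variables $f_{-jh}f_{-jh-dh'}$, $j\in\Z$, are pairwise orthogonal. Indeed, in the product of two of them the largest index occurs only once, so Lemma \ref{process}(iv) applies. By Bessel's inequality, $\sum_j|\E\,v_jv_{j+d}|^2\ll1$ uniformly in $d$.

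Choose signs $\sigma_j$ with $\sigma_jc(j)=|c(j)|$. Two applications of the Cauchy--Schwarz inequality give
\[
\Big(\sum_{j=1}^N|c(j)|\Big)^2\ll\E\Big(\sum_{j=1}^N\sigma_jv_j\Big)^2\ll N+\sum_{d=1}^N\sum_{j=1}^N|\E\,v_jv_{j+d}|\ll N^{3/2}.
\]
Therefore $\sum_{j\ge1}|c(j)|/j<\infty$. So for each $\delta>0$ the primes with $|c(p)|>\delta$ have a convergent sum of reciprocals. By Lemma \ref{entropy}, some prime satisfies both $|c(p)|\le\delta$ and $|c(p)-c(1)|\le\delta$. Hence $c(1)=0$.
\end{proof}

\subsection{Conclusion}
Write $\E'V=\E\,(1+f_0/\lambda)V$. This is integration against a nonnegative measure. By Lemma \ref{process}(v) and \eqref{gap},
\[
\rho:=\E'\psi_0\ge\rho_0>\kappa .
\]
By Lemmas \ref{process}(iii) and \ref{triple}, for nonzero $h,h'$ we have
\[
\E'\psi_0g_h=0,\qquad\E'g_hg_{h'}=\frac{\eps^2}2\one_{h=h'}.
\]
For $a\in A$ put
\[
V_a=\frac{\psi_0}\rho+\frac1{\kappa(1-\eps)}\sum_{h\in J_a}g_h,\qquad\text{and let}\qquad\Gamma=\frac1\rho+\frac{k-1}\kappa .
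\]
The set $J_a$ consists of $k-1$ nonzero integers, and $\eps^2/2=\kappa(1-\eps)^2$. Hence $\E'V_a^2=\Gamma$.

By Lemma \ref{process}(vi), almost surely on the event $\psi_0=1$ some $V_a$ is at least $\Gamma$. Thus $\Gamma^2\psi_0\le\sum_{a\in A}V_a^2$ almost surely. Applying $\E'$ gives $\Gamma\rho\le k$, that is,
\[
1+(k-1)\frac\rho\kappa\le k .
\]
This is impossible, since $k\ge2$ and $\rho>\kappa$. The proof of Theorem \ref{main} is complete. \qed

\end{document}
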